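\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\AND}{AND}
\DeclareMathOperator{\DISJ}{DISJ}
\DeclareMathOperator{\QIC}{QIC}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\restate}[2]{\medskip\noindent\textbf{#1 (restated).} \textsl{#2}\medskip}

\title{Trading quantum communication for rounds and distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantum protocols for set disjointness on $n$ elements, with unlimited memory and prior entanglement. The question is how much of the quadratic quantum speedup survives when the players exchange few messages, or are far apart in a network.
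\begin{itemize}
\item In any network, disjointness requires $\Omega(\sqrt{n\Res})$ rounds, where $\Res$ is the effective resistance between the two inputs. On a path of length $d$ and bandwidth $b\ge\log n$, the complexity is $\Theta(\sqrt{nd/b}+d)$. This closes a polynomial gap left by Le Gall and Magniez~\cite{LM} and by Magniez and Nayak~\cite{MN}.
\item Computing the diameter $D$ of an $N$-node network in the quantum CONGEST model requires $\widetilde\Omega(\sqrt{ND})$ rounds. This matches the algorithm of~\cite{LM}.
\item The two-party complexity of disjointness with $r$ messages is $\Theta(n/r+\sqrt n)$. This removes the polylogarithmic loss in the bound of Braverman et al.~\cite{BGKMT}.
\item The quantum information cost of computing the two-bit AND function with $r\geq3$ messages and error $1/2-\delta$, measured on its zero inputs, is $\Theta(\delta^2/r)$.
\end{itemize}
\end{abstract}

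\section{Introduction}

Information complexity measures a protocol by what its messages reveal. Its best known application is to the set disjointness function $\DISJ_n$, where Alice and Bob hold $x,y\in\{0,1\}^n$ and must decide whether $x_i=y_i=1$ for some $i$. The classical lower bound $\Omega(n)$ can be proved by dividing the information among the coordinates and analyzing a single AND gate~\cite{BJKS}. This gate is now understood in fine detail, both without error~\cite{BGPW} and with error~\cite{DFHL}.

Quantum players can do better. Buhrman, Cleve and Wigderson~\cite{BCW} solved disjointness with $O(\sqrt n\log n)$ qubits, Aaronson and Ambainis~\cite{AA} removed the logarithm, and Razborov~\cite{Raz} proved that $\Omega(\sqrt n)$ qubits are needed. These protocols are distributed versions of Grover's search, and they make about $\sqrt n$ round trips. There are two natural settings in which round trips are expensive. To the best of our knowledge, the complexity of disjointness has remained open in both.

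\paragraph{Few messages:} With $r\le\sqrt n$ messages, one can run the protocol of~\cite{AA} in parallel on blocks of size about $r^2$, at a cost of $O(n/r)$ qubits. Jain, Radhakrishnan and Sen~\cite{JRS} proved a lower bound of $\Omega(n/r^2)$. Using Touchette's quantum information cost~\cite{Tou}, Braverman, Garg, Ko, Mao and Touchette~\cite{BGKMT} improved this to $\Omega(n/(r\log^8 r))$. Their bound for the AND function is indirect: it passes back to disjointness and relies on a strong direct product theorem. They ask for a direct proof.

\paragraph{Long distances:} Suppose that Alice and Bob sit at the ends of a path of length $d$, whose edges carry $O(\log n)$ qubits per round. Then $O(\sqrt{nd}+d)$ rounds suffice. Le Gall and Magniez~\cite{LM} met this problem when they gave an $\widetilde O(\sqrt{ND})$-round quantum algorithm for the diameter of a network. They proved matching lower bounds under the assumption that the nodes have polylogarithmic memory. Without that assumption, the best bounds are those of Magniez and Nayak~\cite{MN}:
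\[
\widetilde\Omega\bigl((nd^2)^{1/3}+\sqrt n\bigr)\ \text{ for the path},\qquad
\widetilde\Omega\bigl((ND^2)^{1/3}+\sqrt N\bigr)\ \text{ for the diameter}.
\]
For example, when $D=N^{1/4}$ the complexity of the diameter was only known to lie between about $N^{1/2}$ and $N^{5/8}$.

\subsection{Our contributions}

We outline the results here, and state them formally in Section~\ref{sec:main}.

\paragraph{Set disjointness in a network:} Give each node a height in $[0,1]$, with Alice at $0$ and Bob at $1$. Charge each transmitted qubit the square of the difference in height that it travels, and let $\cE_t$ be the total charge in round $t$. Theorem~\ref{thm:energy} shows that every bounded-error protocol for $\DISJ_n$ satisfies
\begin{equation}\label{eq:intro}
\sum_t\sqrt{\cE_t}=\Omega(\sqrt n).
\end{equation}
The tight lower bounds for the path and for the diameter follow by letting the height grow linearly from Alice to Bob.

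\paragraph{Set disjointness with few messages:} For two players, $\cE_t$ is the length of the $t$-th message. Hence \eqref{eq:intro} gives the optimal bound $\Omega(n/r)$. It also gives a proof of Razborov's theorem that uses no polynomial approximation.

\paragraph{Information complexity of the AND function:} Behind \eqref{eq:intro} is a direct analysis of one AND gate. Theorem~\ref{thm:and} determines how its information cost depends on the number of messages and on the error.

\paragraph{The method:} Our argument resembles one of Dagan, Filmus, Hatami and Li~\cite{DFHL}. They describe a classical protocol by a \emph{pretend} product distribution, with one factor per player, which performs a random walk as messages are sent. To prove their stability theorem for AND, they bound the change in a quadratic potential of this walk by an information quantity, one message at a time, and sum over the messages.

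Alice's factor tells us how to pass from $x=0$ to $x=1$, whatever $y$ is. Its counterpart here is an operator that acts away from Bob. The operator is built from the states on the three zero inputs of AND, and we pretend that it also maps the state on $(0,1)$ to a fixed multiple of the state on $(1,1)$. This is true at the start of a protocol. It is false at the end of a correct one, so the operator must move.

The idea of comparing the state on $(1,1)$ with local transformations of the other states is due to~\cite{JRS}. There the transformations come from Uhlmann's theorem, and every round is charged for all the information held at that time. Our operator solves a least squares problem, so its squared displacement is bounded by the information in the current message alone. The link between least squares and relative entropy is classical~\cite{Kos,Petz}, and it was used by Carlen and Vershynina~\cite{CV} to prove stability of the data processing inequality.

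In a network we average the operator over all the cuts defined by the heights. On a path, the displacements at different cuts are orthogonal, and this gains a factor of $\sqrt d$. The embedding of AND into disjointness is that of~\cite{Tou}.

\subsection{Preliminaries}

\subsubsection{Notation and basic facts}

All Hilbert spaces are finite dimensional, and $\log$ is in base $2$. The size of a register $M$ is $|M|=\log\dim M$, and a set of registers is treated as one register. The von Neumann entropy $H$ is measured in nats, and
\[
I(A;B|C)=H(AC)+H(BC)-H(C)-H(ABC).
\]
We use the following standard facts (see~\cite{Wil}). Conditional mutual information is nonnegative, it obeys the chain rule $I(A;BB'|C)=I(A;B|C)+I(A;B'|BC)$, and
\begin{equation}\label{eq:dim}
I(M;B|C)\le (2\ln2)\,|M|.
\end{equation}
If $ABCC'$ is in a pure state, then $I(A;B|C)=I(A;B|C')$.

\subsubsection{Communication complexity}

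A \emph{protocol} has finitely many players. Alice has an input $x$, Bob has an input $y$, and the others have no input. The players start with an arbitrary joint pure state that is independent of the inputs. Each round has two parts.
\begin{itemize}
\item In the \emph{local step}, each player applies an isometry to the registers that she holds, producing a memory register and some message registers. Alice's isometry may depend on $x$, and Bob's on $y$.
\item In the \emph{transmission}, each message register is handed to its recipient.
\end{itemize}
The dimensions and the recipients are fixed in advance. After the last round, Bob obtains the output by a projective measurement of his registers, which may depend on $y$. As usual, randomness and intermediate measurements are covered by purification. The \emph{error} is the largest probability of a wrong output over all inputs.

A \emph{two-party protocol} has only Alice and Bob, and one message per round. We write $Q_r(f)$ for the least total size of the messages in a two-party protocol for $f$ with at most $r$ rounds and error at most $1/3$.

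\begin{definition}
A \emph{height function} is a map $\varphi$ from the players to $[0,1]$ with $\varphi(\text{Alice})=0$ and $\varphi(\text{Bob})=1$. The \emph{energy} of round $t$ is
\[
\cE_t=\sum_M|M|\,\bigl(\varphi(\text{sender of }M)-\varphi(\text{recipient of }M)\bigr)^2,
\]
where $M$ ranges over the messages of that round.
\end{definition}

\subsubsection{Information complexity}

Consider a protocol with one-bit inputs, frozen at some moment. Let $\psi_{xy}$ be the joint state vector of all the registers on input $(x,y)$. The inputs themselves do not count as registers. Note that a transmission changes who holds the registers, and leaves the vectors $\psi_{xy}$ as they are. Information is always measured in the pure state
\begin{equation}\label{eq:Psi}
\Psi=\frac1{\sqrt3}\sum_{(x,y)\ne(1,1)}\ket x_X\ket y_Y\ket x_{X'}\ket y_{Y'}\otimes\psi_{xy},
\end{equation}
and we write $R=X'Y'$. Quantities attached to round $t$ are evaluated after its local step.

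\begin{definition}[\cite{Tou}]
In a two-party protocol $\pi$, let $M_t$ be the message of round $t$, and let $A_t,B_t$ be the memories of Alice and Bob. Set
\[
I_t=I(M_t;R|XA_t)=I(M_t;R|YB_t).
\]
The \emph{quantum information cost} of $\pi$ is $\QIC(\pi)=\frac12\sum_tI_t$.
\end{definition}

\section{Main Results}\label{sec:main}

Short deductions are given here, and the remaining proofs occupy Sections~\ref{sec:pretend}--\ref{sec:disj}. Throughout, $0<\delta\le1/2$, and all hidden constants are absolute.

\subsection{Information complexity of the AND function}

\begin{theorem}\label{thm:and}
Every two-party protocol for $\AND$ with error at most $1/2-\delta$ satisfies $\sum_t\sqrt{I_t}=\Omega(\delta)$. For $r\ge3$, the infimum of $\QIC(\pi)$ over such protocols with at most $r$ rounds is $\Theta(\delta^2/r)$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proofand}.
\end{proof}

\subsection{Set disjointness function}

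\begin{theorem}\label{thm:energy}
For every protocol for $\DISJ_n$ with error at most $1/2-\delta$, and every height function,
\[
\sum_t\sqrt{\cE_t}=\Omega(\delta\sqrt n).
\]
If the error is at most $1/400$, then the sum is at least $\sqrt n/33$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proofenergy}.
\end{proof}

\begin{corollary}\label{cor:rounds}
For all $n,r\ge1$, we have $Q_r(\DISJ_n)=\Theta(n/r+\sqrt n)$.
\end{corollary}
\begin{proof}
For two parties $\cE_t=|M_t|$. Let $q=\sum_t|M_t|$. By the Cauchy--Schwarz inequality, $\sum_t\sqrt{|M_t|}\le\sqrt{rq}$. Also $\sum_t\sqrt{|M_t|}\le q$, since each $|M_t|$ is either $0$ or at least $1$. Theorem~\ref{thm:energy} now gives both terms of the lower bound. The upper bound is the known estimate $Q_r(\DISJ_n)=O(n/r)$ for $r\le\sqrt n$, which follows from~\cite{AA} (see~\cite{BGKMT}).
\end{proof}

Now let the players be the vertices of a connected graph, in which the edge $uv$ carries at most $c_{uv}>0$ qubits in each direction per round. If we regard the $c_{uv}$ as conductances, then the effective resistance $\Res$ between Alice and Bob is given by Dirichlet's principle:
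\[
\frac1{\Res}=\min_\varphi\sum_{uv}c_{uv}\,(\varphi(u)-\varphi(v))^2,
\]
where $\varphi$ ranges over height functions.

\begin{corollary}\label{cor:res}
Computing $\DISJ_n$ with error $1/3$ requires $\Omega(\sqrt{n\Res})$ rounds.
\end{corollary}
\begin{proof}
The minimizing $\varphi$ gives $\cE_t\le2/\Res$ in every round.
\end{proof}

\begin{corollary}\label{cor:path}
Let Alice and Bob be the ends of a path with $d$ edges, each carrying $b$ qubits in each direction per round. Computing $\DISJ_n$ with error $1/3$ requires $\Omega(\sqrt{nd/b}+d)$ rounds. This is tight when $b\ge\log n$.
\end{corollary}
\begin{proof}
Here $\Res=d/b$. Moreover, Bob's state is independent of $x$ until round $d$.

For tightness we recall the known protocol (see~\cite{MN}). Split the coordinates into $m=\lceil n/(bd)\rceil$ blocks of size at most $bd$. Bob runs Grover's search for a block that contains an intersection. To make a query, he sends the index of a block to Alice, and she returns it with her bits in that block. He applies the appropriate sign, and a second round trip erases her bits. With pipelining, each of the $O(\sqrt m)$ queries takes $O(d)$ rounds.
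\end{proof}

\subsection{The diameter of a network}

In the quantum CONGEST model the input is the network itself. Each of its $N$ nodes knows $N$, its own identifier and those of its neighbors. In each round it may send $B$ qubits to each neighbor, and at the end every node outputs the answer. The standard bandwidth is $B=O(\log N)$.

\begin{theorem}\label{thm:diam}
Let $3\le D\le N/(4\log N)$. Distinguishing $N$-node networks of diameter $D$ from those of diameter $D+1$, with error $1/3$, requires
\[
\Omega\left(\sqrt{\frac{ND}{B\log N}}\right)
\]
rounds. This holds with unlimited memory and prior entanglement.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proofdiam}.
\end{proof}

Le Gall and Magniez~\cite{LM} compute the diameter in $\widetilde O(\sqrt{ND})$ rounds with the standard bandwidth, so their algorithm is optimal up to logarithmic factors. For $D$ above the range of the theorem, their bound is $\widetilde O(D)$, which already matches the usual $\Omega(D)$ bound from locality.

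\section{A pretend parametrization of quantum protocols}\label{sec:pretend}

In this section we fix the unit vectors $\psi_{00},\psi_{01},\psi_{10}$. Adjoin one qubit to the registers, and put
\[
v=\ket0\otimes\psi_{00}+\ket1\otimes\psi_{10},\qquad w=\ket0\otimes\psi_{01},
\]
\[
\rho=\frac{vv^\dagger+ww^\dagger}3,\qquad \sigma=\frac{\rho+Z\rho Z}2,
\]
where $Z=\ket0\bra0-\ket1\bra1$ acts on the new qubit. Thus $\sigma$ is $\rho$ with its two off-diagonal blocks erased.

For a set $S$ of registers, let $\rho_S$ and $\sigma_S$ be the reduced states on $\mathbb C^2\otimes S$. Clearly $\rho_S\le2\sigma_S$. In the state \eqref{eq:Psi}, the marginal of $XS$ is $\sigma_S$. The marginal of $XX'S$ is $\rho_S$, once $\ket x_X\ket x_{X'}$ is identified with $\ket x$.

\begin{definition}
For a parameter $a>0$, let
\begin{equation}\label{eq:T}
T_S=\int_0^\infty e^{-u\rho_S}\,\rho_S\,e^{-au\sigma_S}\,du.
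\end{equation}
The \emph{pretend operator} of $S$ is the block $L_S=\bra1T_S\ket0$, which acts on $S$. Both operators are extended by the identity to the other registers, and their dependence on $a$ is left implicit.
\end{definition}

Take spectral decompositions $\rho_S=\sum_i\alpha_i\ket{e_i}\bra{e_i}$ and $\sigma_S=\sum_j\beta_j\ket{f_j}\bra{f_j}$, listing only the positive eigenvalues. The support of $\rho_S$ lies in that of $\sigma_S$, so
\begin{equation}\label{eq:sylv}
T_S=\sum_{i,j}\frac{\alpha_i\langle e_i|f_j\rangle}{\alpha_i+a\beta_j}\ket{e_i}\bra{f_j},
\qquad\text{and hence}\qquad \rho_ST_S+aT_S\sigma_S=\rho_S.
\end{equation}

\begin{remark}
Suppose that a classical protocol produces the transcript $\tau$ with probability $p_x(\tau)q_y(\tau)$. Represent it by $\psi_{xy}=\sum_\tau\sqrt{p_x(\tau)q_y(\tau)}\ket\tau\ket\tau$, and let $S$ be Alice's copy of the transcript. Then $L_S$ is diagonal. Its entry at $\tau$ depends only on the ratios $p_0(\tau):p_1(\tau)$ and $q_0(\tau):q_1(\tau)$, that is, on the pretend distribution of~\cite{DFHL}.
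\end{remark}

\begin{lemma}\label{lem:basic}
Let $a\in[1,2]$, and put $h=2a/(4a^2+6a+1)$, so that $h\ge1/8$.
\begin{itemize}
\item[(i)] The operator norm of $L_S$ is at most $1$.
\item[(ii)] If $\psi_{00}=\psi_{01}=\psi_{10}=\psi$, then $L_S\psi=h\psi$.
\item[(iii)] Replace each $\psi_{xy}$ by $(V_x\otimes W_y)\psi_{xy}$, where the $V_x$ are isometries from $S$ to a new set of registers, and the $W_y$ are isometries on the complement of $S$. The pretend operator of the new set is $V_1L_SV_0^\dagger$.
\end{itemize}
\end{lemma}
\begin{proof}
The bound $h\ge1/8$ is equivalent to $4a^2-10a+1\le0$, which holds on $[1,2]$.

(i) For unit vectors $\xi,\eta$, the Cauchy--Schwarz inequality and $\rho_S\le2\sigma_S$ give
\[
|\bra\xi T_S\ket\eta|^2\le\int_0^\infty\bra\xi\rho_Se^{-2u\rho_S}\ket\xi\,du\int_0^\infty2\bra\eta\sigma_Se^{-2au\sigma_S}\ket\eta\,du\le\frac1{2a}.
\]
A block of $T_S$ has norm at most that of $T_S$.

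(ii) Let $\omega$ be the marginal of $\psi$ on $S$, and let $P_\omega$ project onto its support. We have $\rho_S=\rho_*\otimes\omega$ and $\sigma_S=\sigma_*\otimes\omega$, where
\[
\rho_*=\frac13\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\sigma_*=\frac13\begin{pmatrix}2&0\\0&1\end{pmatrix}.
\]
Rescaling $u$ in \eqref{eq:T} on each eigenspace of $\omega$ shows that $T_S=T_*\otimes P_\omega$, where $\rho_*T_*+aT_*\sigma_*=\rho_*$. Applied to $\ket0$, this equation reads
\[
\begin{pmatrix}2+2a&1\\1&1+2a\end{pmatrix}T_*\ket0=\begin{pmatrix}2\\1\end{pmatrix}.
\]
Hence $\bra1T_*\ket0=h$. Finally, $P_\omega\psi=\psi$.

(iii) Let $V=\sum_x\ket x\bra x\otimes V_x$. The vectors $v$ and $w$ become $(V\otimes W_0)v$ and $(V\otimes W_1)w$. So $\rho_S$ and $\sigma_S$ become $V\rho_SV^\dagger$ and $V\sigma_SV^\dagger$, and by \eqref{eq:T}, $T_S$ becomes $VT_SV^\dagger$.
\end{proof}

We next study how $T_S$ depends on $S$. For operators on the qubit and all the registers, define the positive semidefinite Hermitian form
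\[
\langle F,G\rangle_a=\tr(F^\dagger\rho G)+a\tr(F^\dagger G\sigma),\qquad\|F\|_a^2=\langle F,F\rangle_a.
\]
Since $\sigma\ge ww^\dagger/3$, we have
\begin{equation}\label{eq:control}
\bigl\|\bra1F\ket0\,\psi_{01}\bigr\|^2\le\|Fw\|^2\le\frac3a\,\|F\|_a^2.
\end{equation}

\begin{lemma}\label{lem:nested}
Let $S\subseteq S'$.
\begin{itemize}
\item[(i)] If $F$ acts only on $\mathbb C^2\otimes S$, then $\langle F,T_{S'}-T_S\rangle_a=0$ for every $a>0$.
\item[(ii)] We have $\displaystyle\int_0^\infty\|T_{S'}-T_S\|_a^2\,\frac{da}a\le I(S'\setminus S;R\,|\,XS)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:sylv},
\[
\langle F,T_S\rangle_a=\tr\bigl(F^\dagger(\rho_ST_S+aT_S\sigma_S)\bigr)=\tr(F^\dagger\rho_S)=\tr(F^\dagger\rho).
\]
Since $F$ also acts only on $\mathbb C^2\otimes S'$, the same calculation gives $\langle F,T_{S'}\rangle_a=\tr(F^\dagger\rho)$.

(ii) Taking $F=T_S$ above yields $\|T_{S'}-T_S\|_a^2=\|T_{S'}\|_a^2-\|T_S\|_a^2$, and also
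\[
\|T_S\|_a^2=\tr(T_S^\dagger\rho_S)=\sum_{i,j}\alpha_i|\langle e_i|f_j\rangle|^2\,\frac{\alpha_i}{\alpha_i+a\beta_j}.
\]
The weights $\alpha_i|\langle e_i|f_j\rangle|^2$ sum to $1$, and for $\alpha,\beta>0$,
\[
\int_0^\infty\Bigl(\frac\alpha{\alpha+a\beta}-\frac1{1+a}\Bigr)\frac{da}a=\ln\frac\alpha\beta.
\]
Therefore
\[
\int_0^\infty\Bigl(\|T_S\|_a^2-\frac1{1+a}\Bigr)\frac{da}a=\tr(\rho_S\ln\rho_S)-\tr(\rho_S\ln\sigma_S)=H(XS)-H(XX'S).
\]
In the last step we used that $\ln\sigma_S$ is block diagonal, and that $\rho_S$ and $\sigma_S$ have the same diagonal blocks. Subtract this identity from the one for $S'$. The integral in (ii) is then equal to $I(S'\setminus S;X'|XS)$, which is at most $I(S'\setminus S;R|XS)$.
\end{proof}

Messages travel in both directions, so we also have to compare sets that are not nested.

\begin{lemma}\label{lem:cross}
For all sets of registers $S$ and $S'$,
\[
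\|T_S\|_a^2-\langle T_S,T_{S'}\rangle_a=\langle T_S-T_{S\cap S'},\;T_{S\cup S'}-T_{S'}\rangle_a.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:nested}(i), we have $\langle T_S,T_{S\cup S'}\rangle_a=\|T_S\|_a^2$ and $\langle T_{S\cap S'},T_{S\cup S'}-T_{S'}\rangle_a=0$. Now expand the right-hand side.
\end{proof}

Both differences on the right arise from adding the same registers, namely $S\setminus S'$. We denote the corresponding information by
\[
\iota(S,S')=I(S\setminus S';R\,|\,X,S\cap S')+I(S\setminus S';R\,|\,X,S').
\]

\section{The analysis of the AND function}

Fix a protocol with one-bit inputs and any number of players, together with a height function. At any moment, for $\lambda\in(0,1)$, let $S_\lambda$ be the set of registers held by the players of height less than $\lambda$. It contains all of Alice's registers and none of Bob's. Define the averages
\[
\overline T=\int_0^1T_{S_\lambda}\,d\lambda,\qquad\overline L=\bra1\overline T\ket0=\int_0^1L_{S_\lambda}\,d\lambda.
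\]
These are finite convex combinations.

\subsection{A stability result}

Fix a round $t$. The superscripts $-$ and $+$ refer to the moments just before and just after its transmission. The vectors $\psi_{xy}$, and hence the form $\langle\cdot,\cdot\rangle_a$, are the same at both moments. We define the \emph{cost} of the round to be
\begin{equation}\label{eq:J}
J_t=\iint_{0<\lambda<\lambda'<1}\Bigl(\iota(S_\lambda^+,S_{\lambda'}^-)+\iota(S_\lambda^-,S_{\lambda'}^+)\Bigr)\,d\lambda\,d\lambda'.
\end{equation}
Here $S_\lambda^+\setminus S_{\lambda'}^-$ consists of the messages that descend past both levels, and $S_\lambda^-\setminus S_{\lambda'}^+$ consists of those that ascend past both. Thus a pair of levels contributes only if some message crosses both of them.

\begin{lemma}\label{lem:stability}
We have $\displaystyle\int_1^2\bigl\|(\overline L^+-\overline L^-)\psi_{01}\bigr\|^2\,da\le3J_t$.
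\end{lemma}
\begin{proof}
Write $T_\lambda^\pm$ for $T_{S_\lambda^\pm}$, and let $\Delta_\lambda=T_\lambda^+-T_\lambda^-$. Then
\begin{equation}\label{eq:double}
\|\overline T^+-\overline T^-\|_a^2=\iint_{\lambda<\lambda'}2\operatorname{Re}\langle\Delta_\lambda,\Delta_{\lambda'}\rangle_a\,d\lambda\,d\lambda'.
\end{equation}
For $\lambda<\lambda'$ we have $S_\lambda^+\subseteq S_{\lambda'}^+$ and $S_\lambda^-\subseteq S_{\lambda'}^-$. So Lemma~\ref{lem:nested}(i) gives
\[
\langle\Delta_\lambda,\Delta_{\lambda'}\rangle_a=\Bigl(\|T_\lambda^+\|_a^2-\langle T_\lambda^+,T_{\lambda'}^-\rangle_a\Bigr)+\Bigl(\|T_\lambda^-\|_a^2-\langle T_\lambda^-,T_{\lambda'}^+\rangle_a\Bigr).
\]
Apply Lemma~\ref{lem:cross} to each bracket, and use $2\operatorname{Re}\langle F,G\rangle_a\le\|F\|_a^2+\|G\|_a^2$. We obtain
\[
2\operatorname{Re}\langle\Delta_\lambda,\Delta_{\lambda'}\rangle_a\le\sum_{(S,S')}\Bigl(\|T_S-T_{S\cap S'}\|_a^2+\|T_{S\cup S'}-T_{S'}\|_a^2\Bigr),
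\]
where $(S,S')$ ranges over the two pairs in \eqref{eq:J}. By Lemma~\ref{lem:nested}(ii), the integral of each summand against $da/a$ is at most $\iota(S,S')$. Together with \eqref{eq:double}, this shows that
\[
\int_0^\infty\|\overline T^+-\overline T^-\|_a^2\,\frac{da}a\le J_t.
\]
The lemma follows from \eqref{eq:control} with $F=\overline T^+-\overline T^-$.
\end{proof}

\subsection{Lower bound on the costs of the rounds}

\begin{theorem}\label{thm:core}
If the protocol computes $\AND$ with error at most $1/400$, then $\sum_t\sqrt{3J_t}\ge1/16$.
\end{theorem}
\begin{proof}
Fix $a\in[1,2]$, and let $h$ be as in Lemma~\ref{lem:basic}. We follow the vector
\[
z=h\,\psi_{11}-\overline L\,\psi_{01}
\]
through the protocol. At the start all four states coincide, so $z=0$ by Lemma~\ref{lem:basic}(ii).

Consider a local step, and let $U_{xy}$ be the joint isometry applied on input $(x,y)$. For each $\lambda$ it factors as $V_x\otimes W_y$, where $V_x$ acts on $S_\lambda$. By Lemma~\ref{lem:basic}(iii), the vector $L_{S_\lambda}\psi_{01}$ becomes
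\[
V_1L_{S_\lambda}V_0^\dagger(V_0\otimes W_1)\psi_{01}=U_{11}L_{S_\lambda}\psi_{01}.
\]
The isometry $U_{11}$ is the same for all $\lambda$. Hence $z$ becomes $U_{11}z$, and its norm is unchanged.

A transmission changes $z$ by $-(\overline L^+-\overline L^-)\psi_{01}$. Denote the norm of this change in round $t$ by $g_t(a)$. At the end of the protocol, $\|z\|\le\sum_tg_t(a)$.

Let $P$ be Bob's projection for the output $1$ when $y=1$. It commutes with the final $\overline L$, which does not act on his registers. By correctness on $(1,1)$ and $(0,1)$, and by Lemma~\ref{lem:basic}(i),
\[
\|z\|\ge\|Pz\|\ge h\|P\psi_{11}\|-\|\overline LP\psi_{01}\|\ge\frac18\sqrt{\frac{399}{400}}-\frac1{20}\ge\frac1{16}.
\]
Thus $\sum_tg_t(a)\ge1/16$ for every $a\in[1,2]$. Now integrate over $a$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:stability}, $\int_1^2g_t(a)\,da\le\sqrt{3J_t}$.
\end{proof}

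\subsection{Proof of Theorem~\ref{thm:and}}\label{sec:proofand}

\restate{Theorem~\ref{thm:and}}{Every two-party protocol for $\AND$ with error at most $1/2-\delta$ satisfies $\sum_t\sqrt{I_t}=\Omega(\delta)$. For $r\ge3$, the infimum of $\QIC(\pi)$ over such protocols with at most $r$ rounds is $\Theta(\delta^2/r)$.}

\begin{proof}
\textbf{Lower bound:} With two players, the sets $S_\lambda^\pm$ do not depend on $\lambda$. They are $\{A_t\}$ and $\{A_t,M_t\}$, in some order. So the integrand in \eqref{eq:J} is $2I_t$, and $J_t=I_t$.

Run $k=O(1/\delta^2)$ copies of the protocol in parallel and let Bob take the majority, so that the error is at most $1/400$. In round $t$, let $M^j$ and $A^j$ be the message and Alice's memory in copy $j$. Let $E^j$ consist of all the registers of the other copies. By the chain rule and nonnegativity,
\begin{align*}
I(M^1\cdots M^k;R\,|\,XA^1\cdots A^k)&=\sum_jI(M^j;R\,|\,XA^1\cdots A^kM^1\cdots M^{j-1})\\
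&\le\sum_jI(M^j;RE^j\,|\,XA^j)=kI_t.
\end{align*}
The last equality holds because $RE^j$ is obtained from $R$ by the isometry $\ket{xy}\mapsto\ket{xy}\otimes\psi_{xy}^{\otimes(k-1)}$. Theorem~\ref{thm:core} gives $\sum_t\sqrt{3kI_t}\ge1/16$, which is the first claim. By the Cauchy--Schwarz inequality, $\sum_tI_t=\Omega(\delta^2/r)$.

\textbf{Upper bound:} We use amplitude amplification. A related protocol, of cost $O((\log r)/r)$, is described in~\cite{BGKMT}. Let $m=\lfloor(r-1)/2\rfloor$ and $\theta=\arcsin(2\delta)/(2m)$. Alice prepares a qubit $s$ in the state $\cos\theta\ket0+\sin\theta\ket1$. The players then repeat the following $m$ times.
\begin{itemize}
\item Alice computes $c=s\wedge x$ into a fresh qubit and sends it.
\item Bob applies the sign $(-1)^{cy}$ and returns the qubit.
\item Alice uncomputes $c$, and reflects $s$ about its initial state.
\end{itemize}
The final angle of $s$ is $(2m+1)\theta$ on input $(1,1)$, and $\theta$ on the other inputs. Alice rotates these two angles to $\pi/4\pm m\theta$, measures, and sends the result. It equals $1$ with probability $1/2\pm\delta$, as required.

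On the three inputs that occur in \eqref{eq:Psi}, the last message is independent of the input and has $I_t=0$. Every other message has a diagonal state that depends only on $x$, and Bob keeps no memory. Such a message therefore has $I_t=H(c|Y)-H(c|X)=I(c;X|Y)$, a classical quantity. This is at most $I(cs;X|Y)\le\sin^2\theta\cdot\ln2$. The total is $O(m\theta^2)=O(\delta^2/r)$.
\end{proof}

\section{The set disjointness function}\label{sec:disj}

We take the output of $\DISJ_n$ to be $\bigvee_i(x_i\wedge y_i)$.

\subsection{Proof of Theorem~\ref{thm:energy}}\label{sec:proofenergy}

\restate{Theorem~\ref{thm:energy}}{For every protocol for $\DISJ_n$ with error at most $1/2-\delta$, and every height function, $\sum_t\sqrt{\cE_t}=\Omega(\delta\sqrt n)$. If the error is at most $1/400$, then the sum is at least $\sqrt n/33$.}

\begin{proof}
Running $k=O(1/\delta^2)$ copies in parallel reduces the error to $1/400$ and multiplies each $\cE_t$ by $k$. So it suffices to prove the second statement. Let $\pi$ be a protocol with error at most $1/400$.

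For each coordinate $i$ we build a protocol $\pi_i$ for $\AND$, with the same players and messages. For every $j\ne i$, add to the initial state a copy of
\[
\frac1{\sqrt3}\sum_{(x,y)\ne(1,1)}\ket x_{X_j}\ket y_{Y_j}\ket{xy}_{R_j}.
\]
Alice receives $X_j$, and Bob receives $Y_j$. The register $R_j$ goes to Alice if $j<i$, and to Bob if $j>i$. They keep these registers in their memories throughout. On input $(x,y)$ the players run $\pi$, with $(x,y)$ in coordinate $i$, and with $X_j,Y_j$ serving as controls for the other coordinates. No other coordinate contains an intersection, so $\pi_i$ computes $\AND$ with error at most $1/400$.

Rename the systems $X,Y,R$ of $\pi_i$ as $X_i,Y_i,R_i$. In a given round $t$, the state \eqref{eq:Psi} is now the same for all $i$. Let $J_t^{(i)}$ be the cost of this round in $\pi_i$.

Fix $\lambda<\lambda'$, and let $(S,S')$ be one of the two pairs in \eqref{eq:J}, formed from the registers of $\pi$. Both $S$ and $S'$ contain Alice's memory, and neither contains Bob's. The corresponding term $\iota$ for $\pi_i$ is therefore
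\[
\sum_{C}I(S\setminus S';R_i\,|\,X_1\cdots X_n\,R_1\cdots R_{i-1}\,C),
\]
where the sum has the two terms $C=S\cap S'$ and $C=S'$. By the chain rule and \eqref{eq:dim}, its sum over $i$ is
\[
\sum_CI(S\setminus S';R_1\cdots R_n\,|\,X_1\cdots X_n\,C)\le(4\ln2)\,|S\setminus S'|.
\]

A message whose sender and recipient differ in height by $\ell$ crosses both levels for a set of pairs $\lambda<\lambda'$ of area $\ell^2/2$. For each such pair it belongs to exactly one of the two sets $S\setminus S'$. Integrating over the levels, we obtain
\[
\sum_{i=1}^nJ_t^{(i)}\le(2\ln2)\,\cE_t.
\]
Apply Theorem~\ref{thm:core} to each $\pi_i$ and average. By concavity of the square root,
\[
\frac1{16}\le\frac1n\sum_{i=1}^n\sum_t\sqrt{3J_t^{(i)}}\le\sqrt{\frac{6\ln2}n}\,\sum_t\sqrt{\cE_t}.
\]
Since $16\sqrt{6\ln2}<33$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diam}}\label{sec:proofdiam}

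\restate{Theorem~\ref{thm:diam}}{Let $3\le D\le N/(4\log N)$. Distinguishing $N$-node networks of diameter $D$ from those of diameter $D+1$, with error $1/3$, requires $\Omega(\sqrt{ND/(B\log N)})$ rounds. This holds with unlimited memory and prior entanglement.}

The reduction is a version of the bit gadget of Abboud, Censor-Hillel and Khoury~\cite{ACK}, with the cut edges stretched into paths as in~\cite{LM}.

\begin{proof}
Put $d=D-2\ge1$, and choose $n=2^k$ with $N/8<n\le N/4$. Index the coordinates of $x$ and $y$ by strings $i\in\{0,1\}^k$. The network is built as follows.
\begin{itemize}
\item There are $2k+2$ disjoint paths of length $d$. They are labeled by the pairs $(j,c)\in\{1,\dots,k\}\times\{0,1\}$ and by two further symbols $\mathsf x,\mathsf y$. Path $p$ has left end $u_p$ and right end $v_p$. The left ends form a clique, and so do the right ends.
\item For each $i$, a node $a_i$ is adjacent to $u_{(j,i_j)}$ for all $j$, and to $u_{\mathsf y}$. It is adjacent to $u_{\mathsf x}$ if and only if $x_i=0$.
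\item For each $i$, a node $b_i$ is adjacent to $v_{(j,1-i_j)}$ for all $j$, and to $v_{\mathsf x}$. It is adjacent to $v_{\mathsf y}$ if and only if $y_i=0$.
\item So far there are $2n+(2k+2)(d+1)\le N/2+2D\log N\le N$ nodes. Attach leaves to $u_{\mathsf x}$ until there are exactly $N$.
\end{itemize}

We first check that all pairs other than the pairs $(a_i,b_{i'})$ are within distance $d+2$. Two path nodes at positions $s,s'\in\{0,\dots,d\}$ are at distance at most $1+\min\{s+s',2d-s-s'\}\le d+1$. Every node off the paths is within distance $2$ of all the path ends on its side, and so within $d+2$ of every path node. Two such nodes on the same side are at distance at most $3$. A leaf reaches every $b_i$ in $d+2$ steps along path $\mathsf x$.

A walk from $a_i$ to $b_{i'}$ must traverse an entire path. So their distance is $d+2$ if some path has its left end adjacent to $a_i$ and its right end adjacent to $b_{i'}$, and it is $d+3$ otherwise. If $i_j\ne i'_j$ for some $j$, then path $(j,i_j)$ has this property. If $i=i'$, such a path exists exactly when $x_i=0$ or $y_i=0$. Hence the diameter is $D+\DISJ_n(x,y)$.

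An $r$-round algorithm now yields an $r$-round protocol for $\DISJ_n$. Alice simulates the left ends, the leaves and the nodes $a_i$. Bob simulates the right ends and the nodes $b_i$. Each interior path node is a separate player, whose neighborhood does not depend on the inputs. Give the node at position $s$ the height $s/d$. Only the path edges join different players, so
\[
\cE_t\le(2k+2)\,d\cdot\frac{2B}{d^2}=\frac{4B(k+1)}d.
\]
Theorem~\ref{thm:energy} gives $r=\Omega\bigl(\sqrt{nd/(B(k+1))}\bigr)$. Since $n>N/8$, $d\ge D/3$ and $k+1\le\log N$, this is the claimed bound.
\end{proof}

\section{Open problems and concluding remarks}

\begin{itemize}
\item Corollary~\ref{cor:res} is tight for paths of uniform bandwidth $b\ge\log n$. Is it tight up to logarithmic factors in every network, once $n$ is large enough? A first case to consider is a path with one narrow edge and many wider ones.

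\item Theorem~\ref{thm:energy} shows that $\Omega(\delta^2n/r)$ qubits are needed for disjointness with $r$ messages and error $1/2-\delta$. Can $\delta^2$ be replaced by $\delta$? By Theorem~\ref{thm:and}, the information cost of a single AND gate cannot give this improvement.

\item Our argument predicts the state on one input from the other three inputs of a $2\times2$ rectangle. In the problem of approximating the $\ell_\infty$ distance, the corresponding inputs are connected only by a long chain. It would be interesting to find a version of Lemma~\ref{lem:stability} with the optimal dependence on the length of that chain.
\end{itemize}

\end{document}
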